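\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Infinitely many traveling waves with the same speed]{Infinitely many traveling waves with the same speed for the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $m\geq2$ and at every sufficiently small speed, we prove that the Gross-Pitaevskii equation has infinitely many traveling waves of finite energy. In the plane, their number grows at least exponentially with the energy. The solutions are strings of arbitrarily many vortices of alternating sign, kept under tension by vortices of higher degree at the ends. The vortices lie on a line if $m=2$ and on concentric spheres if $m\geq3$. The gluing is uniform in the number of vortices and does not require the vortex configuration to be nondegenerate.
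\end{abstract}

\maketitle

\section{Introduction}

A weakly interacting superfluid filling $\R^m$, $m\geq2$, is described by the Gross-Pitaevskii equation
\[
i\partial_t\Phi=\Delta\Phi+(1-|\Phi|^2)\Phi .
\]
Write $X=(X',y)\in\R^{m-1}\times\R$. A wave $\Phi=U(X',y-\ve t)$ of speed $\ve>0$ corresponds to a solution of
\begin{equation}\label{TW}
E(U):=\Delta U+i\ve\partial_yU+(1-|U|^2)U=0\quad\text{in }\R^m .
\end{equation}
We look for solutions which tend to $1$ at infinity and have finite energy
\[
\cE(U)=\int_{\R^m}\frac12|\nabla U|^2+\frac14(1-|U|^2)^2 .
\]
For $\ve=0$ and $m=2$, \eqref{TW} is the Ginzburg-Landau equation. We denote its radial vortex of degree $d$ by $v_d=S_{|d|}(r)e^{id\theta}$.

\medskip

Jones, Putterman and Roberts \cite{JPR} predicted a branch of solutions for $0<\ve<\sqrt2$, and Gravejat \cite{Gr} excluded supersonic waves. Vortex pairs and rings of small speed were obtained in \cite{BS,BOS,Ch}, and minimizers at fixed momentum in \cite{BGS2}. The existence of one wave at each subsonic speed is due to Mari\c{s} \cite{Ma} for $m\geq3$. In the plane it was proved for almost every speed by Bellazzini and Ruiz \cite{BR}, and recently for every speed by Gui, Lai, Qin and Wei \cite{GLQW}. Chiron and Pacherie \cite{CP} showed that the planar minimizer of large momentum is unique up to symmetries.

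\medskip

Much less is known about how many waves there are. Chiron and Scheid \cite{CS} computed several excited branches numerically. Liu and Wei \cite{LW} constructed planar waves with $n(n+1)/2$ vortex pairs, $n\leq34$, located at the roots of Adler-Moser polynomials. Ao, Huang, Liu and Wei \cite{AHLW} constructed waves with several rings in $\R^3$. In these constructions the configuration is fixed first, and the speed must then lie below a threshold which depends on it. They therefore give finitely many waves at any one speed, and this would remain so without the restriction $n\leq34$. Our main result removes this dependence, for a different family of configurations.

We call two solutions \emph{distinct} if they are not related by an isometry of $\R^m$, a constant phase and possibly complex conjugation.

\begin{theorem}\label{main}
For each $m\geq2$ there exist $\ve_0,c>0$ such that, for every $\ve\in(0,\ve_0)$, equation \eqref{TW} has infinitely many distinct solutions of finite energy. For all large $\Lambda$, the number of distinct solutions with $\cE(U)\leq\Lambda$ is at least
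\[
\exp\Big(\frac{c}{|\ln\ve|}\,\big(\ve^{m-2}\Lambda\big)^{\frac1{m-1}}\Big).
\]
\end{theorem}

To describe the solutions, put $x=X'$ if $m=2$, $x=|X'|$ if $m\geq3$, and $z=x+iy$. A function is called \emph{symmetric} if it depends only on $z$ and $U(\bar z)=\overline{U(z)}$. Let $n\geq0$ and $N=2n+2$. A list of degrees $\mathbf d=(d_1,\dots,d_N)$ is called \emph{admissible} if it has the following form.
\begin{itemize}
\item If $m=2$: $\mathbf d=(-M,\sigma_1,-\sigma_1,\dots,\sigma_n,-\sigma_n,M)$, where $M\in\{2,3\}$ and $\sigma_j\in\{1,\dots,M-1\}$.
\item If $m\geq3$: $\mathbf d=(-2,\sigma_1,-\sigma_1,\dots,\sigma_n,-\sigma_n,3)$, where $\sigma_j\in\{1,2\}$, and $\sigma_j=1$ for $j\leq n/2$. In this case we set $M=3$.
\end{itemize}
We write $K=\sum_jd_j^2$, so that $N\leq K\leq9N$.

\begin{theorem}\label{strings}
There exist $\ve_0,C>0$, depending only on $m$, with the following property. For every $\ve\in(0,\ve_0)$ and every admissible $\mathbf d$, of any length, there are real numbers $a_1<\dots<a_N$ with $C^{-1}\leq\ve(a_{j+1}-a_j)\leq C$, and a symmetric solution $U$ of \eqref{TW} tending to $1$ at infinity, such that:
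\begin{itemize}
\item[(i)] $U(a_j+\cdot)=\pm v_{d_j}+o(1)$ in $C^1_{loc}$, and $|U|=S_{|d_j|}(|z-a_j|)+o(1)$ at all points $z$ for which $a_j$ is the nearest of $a_1,\dots,a_N$;
\item[(ii)] if $m=2$, then $\cE(U)=(\pi+o(1))K|\ln\ve|$;
\item[(iii)] if $m\geq3$, then $a_j=(m-2+o(1))K|\ln\ve|/\ve$ and
\[
\cE(U)=(\pi+o(1))\,|\mathbb S^{m-2}|\,a_1^{m-2}K|\ln\ve| .
\]
\end{itemize}
Here $o(1)\to0$ as $\ve\to0$, uniformly in $\mathbf d$ and $j$.
\end{theorem}

In the plane, one may prescribe the momentum
\[
\mathcal P(U)=\frac12\int_{\R^2}\langle i\partial_yU,U-1\rangle
\]
instead of the speed. Here and below $\langle a,b\rangle=\re(a\bar b)$.

\begin{theorem}\label{momentum}
Let $m=2$. There is $c>0$ such that for every sufficiently large $p$ there are at least $e^{cp}$ distinct finite energy traveling waves with momentum $p$.
\end{theorem}

\begin{remark}
Thus a fixed small speed imposes no bound on the energy of a wave, on its number of vortices, or on the diameter of its zero set. In $\R^3$ our solutions consist of arbitrarily many concentric rings in one plane. In $\R^2$, if $(\sigma_1,\dots,\sigma_n)$ is not a palindrome, the wave has no axis of symmetry parallel to its direction of motion.
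\end{remark}

\begin{remark}
We use the nondegeneracy of $v_2$ and $v_3$, proved in the recent preprint \cite{DLMWY} of del Pino, Liu, Musso, Wei and Yang. The infinite planar family with $M=2$ does not need $v_3$. Our method is restricted to small speeds. We do not know whether there are infinitely many waves at every subsonic speed.
\end{remark}

The proof is a Lyapunov-Schmidt reduction. The form of the perturbation and the blow-up argument at the cores come from \cite{DKM,LinWei}, and the oddness of the phase was already exploited in \cite{LinWei,LW}. Reductions which are uniform in the number of bumps are known for exponentially decaying spikes \cite{LNW,AW}. For vortices the difficulty is that the forces decay only like $1/r$, and that small errors in the individual forces may add up along the string.

Three observations overcome this. First, the partial sums of the degrees are bounded, so the velocity field of the whole string obeys the same bound as that of the nearest vortex. Second, the barrier $|y|^{1/4}$ controls the phase correction regardless of how many vortices lie on $\{y=0\}$. Third, we never estimate the force on a single vortex. We compute the total force on all vortices to one side of a gap as the flux of the stress tensor through that gap. (For identities of this kind, see \cite{Gui,WY}.) This flux has a definite sign when the gap is very short or very long, whatever the other gaps are, and the Poincar\'e-Miranda theorem applies.

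\medskip

Section \ref{location} treats the finite dimensional problem. Section \ref{prelim} contains the facts we need about a single vortex. The solutions are constructed in Section \ref{construction}.

\section{Vortex location and the tension of a string}\label{location}

Unless otherwise stated, the constants $C,c$, the terms $O(\cdot)$ and $o(1)$, and the smallness required of $\ve$ depend only on $m$ and on the number of derivatives involved. In particular they do not depend on $N$, on $\mathbf d$, or on the parameters $g,\nu$ below.

\subsection{The balancing system}

Fix an admissible $\mathbf d$. For $0\leq k\leq N$ set
\[
s_k=\sum_{j>k}d_j,\qquad K_k=\sum_{j>k}d_j^2 .
\]
Then $s_k=M$ for odd $k$, $s_{2j}=M-\sigma_j$ for $1\leq j\leq n$, and $s_N=0$. Moreover $s_0=0$ if $m=2$, and $s_0=1$ if $m\geq3$.

Let $\delta=10^{-4}$. Put $\delta_k=12\delta$ for odd $k$ and $\delta_k=\delta$ for even $k$. We place the vortices at
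\begin{equation}\label{box}
a_1=R,\qquad a_{k+1}=a_k+\frac{g_k}{\ve},\qquad g_k\in[\delta_k,400],\quad1\leq k\leq N-1 .
\end{equation}
If $m=2$, we take $R=K|\ln\ve|/\ve$ and set $\nu=0$. If $m\geq3$, the radius is an additional unknown, which we write as
\begin{equation}\label{radius}
R=\frac{(m-2)K|\ln\ve|}{\nu\ve},\qquad\nu\in\Big[\frac78,\frac98\Big].
\end{equation}
In both cases $a_j=R\,(1+O(|\ln\ve|^{-1}))$, so $R\leq a_j\leq2R$.

Let $s$ be the step function on $\R$ equal to $s_k$ on $(a_k,a_{k+1})$ and to $0$ on $(a_N,\infty)$. If $m=2$, we let $s=0$ on $(-\infty,a_1)$. If $m\geq3$, we let $s=1$ on $[0,a_1)$ and require $s$ to be even. Thus $0\leq s\leq M\leq3$. Let $\Sigma$ be the set of jump points of $s$, and for $b\in\Sigma$ put $d(b)=s(b^-)-s(b^+)$. Then $d(a_j)=d_j$. When $m\geq3$, $\Sigma$ also contains the mirror points $-a_j$. Define
\begin{equation}\label{H}
H(z)=\sum_{b\in\Sigma}\frac{d(b)}{z-b}=\int_\R\frac{s(t)}{(z-t)^2}\,dt,
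\end{equation}
where the second expression holds for $y\neq0$. The \emph{tension} in the $k$-th gap is
\[
T_k=\frac2\ve\sum_{\substack{b,b'\in\Sigma\\ b\leq a_k<b'}}\frac{d(b)d(b')}{b-b'} .
\]
We shall see that, at main order, the location of the vortices is determined by
\begin{equation}\label{balance}
T_k=s_k-\nu\frac{K_k}{K},\qquad1\leq k\leq N-1,
\end{equation}
together with $\nu=1$ when $m\geq3$. The term $s_k$ is the Magnus force on the vortices to the right of the gap, and the last term comes from their curvature. For $m=2$, taking differences in \eqref{balance} gives the usual equations for translating point vortices,
\begin{equation}\label{point}
\sum_{k\neq j}\frac{d_k}{a_j-a_k}=-\frac\ve2,\qquad1\leq j\leq N .
\end{equation}

\begin{lemma}\label{field}
We have $|H(z)|\leq12/\operatorname{dist}(z,\Sigma)$. Moreover, for $a_k<x<a_{k+1}$,
\[
\int_\R H(x+iy)^2\,dy=2\pi\ve T_k .
\]
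\end{lemma}

\begin{proof}
Let $r=\operatorname{dist}(z,\Sigma)$. By continuity we may assume $y\neq0$ and $x\notin\Sigma$. Since $\int_\R(z-t)^{-2}dt=0$, we may replace $s(t)$ by $s(t)-s(x)$ in \eqref{H}. If $s(t)\neq s(x)$, some point of $\Sigma$ lies between $t$ and $x$, and then $|z-t|\geq r$. Hence
\[
|H(z)|\leq3\int_\R\max(r,|x-t|)^{-2}\,dt=\frac{12}r .
\]
For the second assertion, close the contour to the left. The residue of $H^2$ at $b$ is $2d(b)\sum_{b'\neq b}d(b')/(b-b')$. The terms in which both points lie to the left of $x$ cancel in pairs, and the others give the stated value.
\end{proof}

\subsection{The tension on the faces of the parameter box}

It is known that point vortices of alternating sign on a circle around a cylinder have an equilibrium \cite{MST}. We need a statement for finite strings which is uniform in their length and stable under perturbation.

\begin{proposition}\label{faces}
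For all parameters as in \eqref{box}, \eqref{radius}, and $1\leq k\leq N-1$,
\[
T_k-s_k+\nu\frac{K_k}K\ \begin{cases}\ \geq1&\text{if }g_k=\delta_k,\\ \ \leq-\frac1{20}&\text{if }g_k=400.\end{cases}
\]
\end{proposition}

\begin{proof}
We first check that
\begin{equation}\label{target}
\frac1{10}\leq s_k-\nu\frac{K_k}K\leq3 .
\end{equation}
This is clear if $m=2$ or $s_k\geq2$. Otherwise $m\geq3$ and $k=2j$ with $\sigma_j=2$, so that $k\geq N/2$ by admissibility. Then $K-K_k\geq k+3$ and $K_k\leq4(N-k)+5\leq4k+5$. Hence $K_k/K\leq4/5$, and \eqref{target} follows from $\nu\leq9/8$.

For $t>0$ define
\begin{align*}
\alpha_-(t)&=-\sum_{b\leq a_k}d(b)e^{-t\ve(a_k-b)}=\int_0^\infty\big(s_k-s(a_k-\xi/\ve)\big)\,te^{-t\xi}\,d\xi,\\
\alpha_+(t)&=\sum_{b\geq a_{k+1}}d(b)e^{-t\ve(b-a_{k+1})}=\int_0^\infty\big(s_k-s(a_{k+1}+\xi/\ve)\big)\,te^{-t\xi}\,d\xi .
\end{align*}
The integral expressions are obtained by writing each difference of values of $s$ as a sum of jumps. From the sums we get
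\[
T_k=2\int_0^\infty e^{-tg_k}\alpha_-(t)\alpha_+(t)\,dt .
\]
Since $|\alpha_\pm|\leq3$, we have $T_k\leq18/g_k$. This is less than $1/20$ when $g_k=400$.

Suppose that $k$ is odd and $g_k=12\delta$. Then $s_k-s\geq0$ everywhere, and $s_k-s\geq1$ on the two adjacent intervals, which have length at least $\delta/\ve$. Thus $\alpha_\pm\geq1-e^{-\delta t}$, and
\[
T_k\geq\frac2\delta\Big(\frac1{12}-\frac2{13}+\frac1{14}\Big)=\frac1{546\,\delta}>4 .
\]

Suppose that $k=2j$ and $g_k=\delta$. We have $s_k-s=-\sigma_j+(M-s)$, and $M-s$ vanishes on the two adjacent intervals, which have length at least $12\delta/\ve$. Thus $0\leq\alpha_\pm+\sigma_j\leq3e^{-12\delta t}$. It follows that $\alpha_-\alpha_+\geq\sigma_j(\sigma_j-6e^{-12\delta t})$, and
\[
T_k\geq\frac{2\sigma_j}\delta\Big(\sigma_j-\frac6{13}\Big)>4 .
\]
Combining these three estimates with \eqref{target} completes the proof.
\end{proof}

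\begin{remark}
Higher degrees are necessary for planar strings. If all $d_j=\pm1$ and \eqref{point} holds, then $\psi=e^{\ve z/2}\prod_j(z-a_j)^{d_j}$ satisfies
\[
\psi''=\Big(\frac{\ve^2}4+\sum_{d_j=-1}\frac2{(z-a_j)^2}\Big)\psi .
\]
Expanding at a pole gives the condition $\sum_{k\neq j}(a_j-a_k)^{-3}=0$ of \cite{AMM}, where $j,k$ range over the negative vortices. For real points this fails at the rightmost one, unless there is only one pair.
\end{remark}

\section{Preliminaries on the Ginzburg-Landau vortices}\label{prelim}

The vortex $v_d$ is smooth, and its profile $S=S_{|d|}$ satisfies $S'>0$ and $S=1+O(r^{-2})$; see \cite{CEQ,HH}. More generally,
\begin{equation}\label{profile}
|\partial_r^k(S-1)|\leq Cr^{-2-k}\qquad\text{for }r\geq1 .
\end{equation}
Indeed, by induction on $k$, the bounded function $h=S^{(k)}$ satisfies an equation $h''+h'/r-(2+o(1))h=O(r^{-2-k})$ as $r\to\infty$, and the maximum principle applies.

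The linearized operator at $v_d$ is
\[
L_d\eta=(\partial_x^2+\partial_y^2)\eta+(1-|v_d|^2)\eta-2\langle v_d,\eta\rangle v_d .
\]
If $\eta=e^{id\theta}(w+iS\phi)$ with $w,\phi$ real, then in $\R^2\setminus\{0\}$
\begin{equation}\label{polar}
\begin{aligned}
e^{-id\theta}L_d\eta={}&\Delta w+\big(1-3S^2-d^2r^{-2}\big)w-2dS\,\nabla\theta\cdot\nabla\phi\\
&+i\big(S\Delta\phi+2\nabla S\cdot\nabla\phi+2d\,\nabla\theta\cdot\nabla w\big).
\end{aligned}
\end{equation}
The following result is classical for $|d|=1$ \cite{PR,DFK}. For $|d|=2,3$ it is Theorem 1.1 of \cite{DLMWY}. Negative degrees follow by conjugation.

\begin{theorem}\label{nondeg}
If $1\leq|d|\leq3$, every bounded $C^2$ solution of $L_d\eta=0$ in $\R^2$ is a real linear combination of $iv_d$, $\partial_xv_d$ and $\partial_yv_d$.
\end{theorem}

The uniformity of our linear theory comes from the next lemma.

\begin{lemma}\label{barrier}
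Let $m\geq2$, $R\geq1$ and
\begin{equation}\label{mu}
\mu(X)=\big(1+|X|^2/R^2\big)^{-\frac{2m-3}4}.
\end{equation}
Suppose that $q$ is locally H\"older continuous in $\R^m$, odd in $y$, and $|q|\leq|y|^{-7/4}\mu$. Then $\Delta\phi=q$ has a unique solution which is odd in $y$ and is $o(|X|)$ at infinity. It satisfies $|\phi|\leq\frac{16}3|y|^{1/4}\mu$.
\end{lemma}

\begin{proof}
Let $\tau=m-\frac32$ and $W=R^2+|X|^2$. Then $\nabla\mu=-\tau\mu X/W$, and
\[
\frac{\Delta\mu}\mu=\frac{(\tau^2+2\tau)|X|^2}{W^2}-\frac{m\tau}W\leq\frac\tau{2W}.
\]
Therefore, for $y>0$,
\[
\frac{\Delta(y^{1/4}\mu)}{y^{1/4}\mu}=-\frac3{16y^2}-\frac\tau{2W}+\frac{\Delta\mu}\mu\leq-\frac3{16y^2}.
\]
Solve $\Delta\phi=q$ in a ball centered at the origin, with zero boundary values. The solution is odd, so it vanishes on $\{y=0\}$. The maximum principle in the upper half ball gives the stated bound. We then let the radius tend to infinity. Uniqueness follows from Liouville's theorem.
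\end{proof}

We need Theorem \ref{nondeg} for solutions whose phase may grow. Fix a smooth radial function $\beta\geq0$, $\beta\not\equiv0$, supported in the unit disc.

\begin{lemma}\label{liouville}
Let $1\leq|d|\leq3$ and $\lambda\in\R$. Let $\eta=e^{id\theta}(w+iS\phi)\in C^2(\R^2)$ be symmetric, with
\[
L_d\eta=\lambda\beta\,\partial_xv_d,\qquad\int_{\R^2}\beta\langle\eta,\partial_xv_d\rangle=0 .
\]
Assume that $|w|+r|\nabla w|+r^{-1}|\phi|+|\nabla\phi|\leq Cr^{-3/4}$ for $r\geq1$. Then $\lambda=0$ and $\eta=0$.
\end{lemma}

\begin{proof}
At infinity $|\eta|+r|\nabla\eta|=O(r^{1/4})$ and $|\partial_xv_d|+r|\nabla\partial_xv_d|=O(r^{-1})$. Multiply the equation by $\partial_xv_d$ and integrate over a disc of radius $t$. The boundary terms are $O(t^{-3/4})$, and $L_d\partial_xv_d=0$. Hence $\lambda=0$.

The imaginary part of \eqref{polar} now gives $\Delta\phi=O(r^{-11/4})$. The function $\phi$ is odd in $y$. After cutting it off near the origin, Lemma \ref{barrier} with $m=2$ and $R=1$ shows that it is bounded. So $\eta$ is bounded, and Theorem \ref{nondeg} applies. By symmetry $\eta$ is a multiple of $\partial_xv_d$, and by orthogonality it is zero.
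\end{proof}

\section{Construction of the vortex strings}\label{construction}

\subsection{The approximate solution and its error}

Let $(r_j,\theta_j)$ be polar coordinates around $a_j$ in the $z$ plane, and put
\[
r=\min_jr_j,\qquad\rho=1+r,\qquad\ell=\frac\delta{8\ve}.
\]
The discs $\{r_j<4\ell\}$ are disjoint. Fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Write $\chi_t=\chi(r/t)$ for $1\leq t\leq\ell$, and $\zeta_j=1-\chi(r_j/\ell)$.

For $y\neq0$ let
\[
\Theta_0(z)=\int_\R\frac{y\,s(t)}{(x-t)^2+y^2}\,dt .
\]
This function is odd in $y$ and satisfies
\begin{equation}\label{theta0}
|\Theta_0|\leq3\pi,\qquad\Theta_0(x,0^\pm)=\pm\pi s(x),\qquad\partial_y\Theta_0+i\partial_x\Theta_0=H .
\end{equation}
Since $s$ takes integer values, $\Theta_0$ is smooth modulo $2\pi$ away from $\Sigma$, and its derivatives are understood in this sense. It has no jump in $|z|>2R$. Our approximate solution is $u=Ae^{i\Theta}$, where
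\[
A=1+\sum_j\zeta_j\big(S_{|d_j|}(r_j)-1\big),\qquad\Theta=\Big(1-\chi\Big(\frac{|z|}{3R}\Big)\Big)\Theta_0 .
\]
It is symmetric, and $u=1$ for $|z|\geq6R$. We split the velocity field into the part due to the nearest vortex and a remainder:
\[
\nabla\Theta=B+D,\qquad B=\sum_j\zeta_jd_j\nabla\theta_j .
\]
From now on $\nabla$, $\Div$ and $\Delta$ act in $\R^m$. On functions of $z$ we have $\Delta=\Delta_z+\frac{m-2}x\partial_x$, where $\Delta_z=\partial_x^2+\partial_y^2$.

\begin{lemma}\label{coeff}
In the region $r\geq1$, for each $k\geq0$,
\begin{gather*}
|\nabla^k(A-1)|\leq C\rho^{-2-k},\qquad|\nabla^{k+1}\Theta|+|\nabla^kB|\leq C\rho^{-1-k},\\
|\nabla^kD|\leq C\ve\rho^{-k},\qquad|\nabla^k\Delta\Theta|+|\nabla^k\Div(AB)|\leq CR^{-1}\rho^{-1-k}.
\end{gather*}
For $r_j\leq\ell$ we have $u=\gamma_j\,v_{d_j}(z-a_j)$, where $\gamma_j$ is smooth and symmetric, $|\gamma_j|=1$, $\gamma_j(a_j)=\pm1$ and $|\nabla^k\gamma_j|\leq C\ve^k$.
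\end{lemma}

\begin{proof}
Consider first derivatives in the $z$ plane. The bounds on $A$ and $B$ follow from their definitions and \eqref{profile}. Lemma \ref{field} and Cauchy's estimates give the bound on $\nabla\Theta$; note that $\rho$ is comparable to $R$ in the cutoff region $3R\leq|z|\leq6R$.

The function $H-d_j/(z-a_j)$ is holomorphic in $r_j\leq4\ell$ and bounded by $C/\ell$ on the boundary. So its $k$-th derivative is $O(\ve^{k+1})$ in $r_j\leq2\ell$. This gives the assertions on $\gamma_j=e^{i(\Theta-d_j\theta_j)}$, and on $D$ for $r\leq\ell$. For $r\geq\ell$ the bound on $D$ follows from $\rho^{-1}\leq C\ve$. The planar divergence of $AB$ vanishes, because $A$ and $\zeta_j$ are radial around $a_j$. Finally, $\Delta_z\Theta$ is supported in the cutoff region. This proves the lemma for $m=2$.

Let $m\geq3$. All the functions in question vanish for $|z|\geq6R$, so we may assume $\rho\leq CR$. Where $x\geq R/2$, we have $1/x\leq2/R$ and $|\nabla^kx|\leq CR^{1-k}$, and the estimates follow from the planar ones. Where $x\leq R/2$, we have $A=1$, $B=0$ and $\rho\geq R/2$. There $\Theta$ is, modulo $2\pi$, a smooth even function of $x$ whose $k$-th derivatives in $z$ are $O(R^{-k})$. It is therefore a smooth function of $X$ with the same bounds.
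\end{proof}

We now introduce the norms. With $\mu$ as in \eqref{mu}, let
\[
\omega=\rho^{-3/4}\mu .
\]
The function $\rho$ is $1$-Lipschitz and $1\leq\rho\leq|X|+2R$. Hence $\rho$ and $\mu$ vary by a bounded factor on each ball $B(X,\rho(X)/2)$, and by a factor at most $C(1+|\xi|)^m$ under translation by $\xi$. For a weight $W$ set
\[
\|f\|_{k,W}=\sup_{X\in\R^m}\frac1{W(X)}\big\|f\big(X+\rho(X)\,\cdot\big)\big\|_{C^{k,1/2}(B_{1/4})}.
\]
Then
\begin{equation}\label{product}
\|f\tilde f\|_{k,W\tilde W}\leq C\|f\|_{k,W}\|\tilde f\|_{k,\tilde W},\qquad\|\nabla f\|_{k-1,W/\rho}\leq C\|f\|_{k,W}.
\end{equation}
For symmetric functions $\eta$ and $h$ we always write, in $r>0$,
\[
\eta=e^{i\Theta}(w+iA\phi),\qquad h=e^{i\Theta}(p+iq).
\]
The real functions $w,p$ are even in $y$, and $\phi,q$ are odd. Define
\begin{align*}
\|\eta\|_*&=\|\eta\|_{C^{2,1/2}(r\leq9)}+\|\chi_4w\|_{1,\omega}+\|\chi_4\phi\|_{2,\rho\omega},\\
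\|h\|_{**}&=\|h\|_{C^{0,1/2}(r\leq9)}+\|\chi_4p\|_{1,\omega}+\|\chi_4q\|_{0,\omega/\rho}.
\end{align*}
A norm on $\{r\leq t\}$ means the maximum over $j$ of the norms on the discs $\{r_j\leq t\}$. The size of the error is measured by
\begin{equation}\label{kappa}
\kappa:=\ve+R^{-1/4}\leq C\big(\ve/|\ln\ve|\big)^{1/4}.
\end{equation}

\begin{lemma}\label{error}
We have $\|E(u)\|_{**}\leq C\kappa$ and $\|E(u)\|_{C^{0,1/2}(r\leq9)}\leq C\ve$.
\end{lemma}

\begin{proof}
The second estimate follows from $u=\gamma_jv_{d_j}$ and $R^{-1}\leq C\ve$. For $r\geq1$, using $\nabla A\cdot B=0$, we find $E(u)=e^{i\Theta}(p+iq)$ with
\begin{align*}
p&=\big[\Delta A+(1-A^2-|B|^2)A\big]-A\big(D\cdot(B+\nabla\Theta)+\ve\partial_y\Theta\big),\\
q&=A\Delta\Theta+2\nabla A\cdot D+\ve\partial_yA .
\end{align*}
The bracket equals $\frac{m-2}x\partial_xA$ for $r\leq\ell$, is $O(\ell^{-2})$ for $\ell\leq r\leq2\ell$, and vanishes for $r\geq2\ell$. By Lemma \ref{coeff},
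\[
|\nabla^kp|\leq C\ve\rho^{-1-k},\qquad|\nabla^kq|\leq C\big(R^{-1}\rho^{-1}+\ve\rho^{-3}\big)\rho^{-k}.
\]
Both functions are supported in $|z|\leq6R$. There $\mu\geq c$ and $R^{-1}\rho^{-1}\leq CR^{-1/4}\rho^{-7/4}$.
\end{proof}

\subsection{Linear theory, uniformly in the number of vortices}

\begin{lemma}\label{model}
The tempered solution of $\Delta w-2w=p$ satisfies $\|w\|_{1,\omega}\leq C\|p\|_{1,\omega}$. If $q$ is odd in $y$ and $\|q\|_{0,\omega/\rho}<\infty$, the solution of $\Delta\phi=q$ given by Lemma \ref{barrier} satisfies $\|\phi\|_{2,\rho\omega}\leq C\|q\|_{0,\omega/\rho}$.
\end{lemma}

\begin{proof}
By the behavior of the weights under translation,
\[
\|p(\cdot-\xi)\|_{1,\omega}\leq C(1+|\xi|)^C\|p\|_{1,\omega}.
\]
The fundamental solution of $2-\Delta$ is integrable and decays exponentially, which gives the first estimate. Since $|y|\leq\rho$, we have $\omega/\rho\leq|y|^{-7/4}\mu$ and $|y|^{1/4}\mu\leq\rho\omega$. Lemma \ref{barrier} therefore gives $|\phi|\leq C\|q\|_{0,\omega/\rho}\,\rho\omega$. We conclude by interior Schauder estimates on the balls $B(X,\rho(X)/2)$.
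\end{proof}

Let $\tilde\Delta=\Delta_z+\chi_1\frac{m-2}x\partial_x$, which equals $\Delta$ for $r\geq2$. We approximate the linearization at $u$ by $\cL\eta=e^{i\Theta}(\cL_1+i\cL_2)$, where
\begin{align*}
\cL_1&=\tilde\Delta w+(1-3A^2-|B|^2)w-2AB\cdot\nabla\phi,\\
\cL_2&=A\tilde\Delta\phi+2\nabla A\cdot\nabla\phi+2B\cdot\nabla w .
\end{align*}
By \eqref{polar}, in $r_j\leq\ell$ and with $L_{d_j}$ centered at $a_j$,
\begin{equation}\label{core}
\cL\eta=\gamma_jL_{d_j}(\bar\gamma_j\eta)+\chi_1\frac{m-2}xe^{i\Theta}(\partial_xw+iA\partial_x\phi).
\end{equation}
Thus $\cL$ extends across the cores. It is the Laplacian plus a real-linear first order operator with smooth coefficients, and it preserves symmetry. Put
\[
Z_j=\gamma_j\,(\beta\,\partial_xv_{d_j})(z-a_j).
\]

\begin{proposition}\label{linear}
Let $\ve$ be small. For every symmetric $h$ with $\|h\|_{**}<\infty$, there are a unique symmetric $\eta\in C^{2,1/2}_{loc}$ with $\|\eta\|_*<\infty$ and a unique $\lambda\in\R^N$ such that
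\begin{equation}\label{projected}
\cL\eta=h+\sum_j\lambda_jZ_j,\qquad\int_{\R^m}\langle\eta,Z_j\rangle=0\quad(1\leq j\leq N).
\end{equation}
Moreover $\|\eta\|_*+\max_j|\lambda_j|\leq C\|h\|_{**}$.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to the cores.} Let $(\eta,\lambda)$ be a solution with $\|\eta\|_*<\infty$. For $8\leq t\leq\ell/3$, the functions $\hat w=\chi_tw$ and $\hat\phi=\chi_t\phi$ satisfy, in $\R^m$,
\begin{align*}
\Delta\hat w-2\hat w&=\chi_tp+(3A^2-3+|B|^2)\hat w+2AB\cdot\nabla\hat\phi+\Gamma_1,\\
\Delta\hat\phi&=A^{-1}\big(\chi_tq-2\nabla A\cdot\nabla\hat\phi-2B\cdot\nabla\hat w\big)+\Gamma_2 .
\end{align*}
The commutators $\Gamma_1,\Gamma_2$ are of first order in $(w,\phi)$ and supported in $t\leq r\leq2t$. Let $Y=\|\hat w\|_{1,\omega}+\|\hat\phi\|_{2,\rho\omega}$. By Lemma \ref{coeff} and \eqref{product}, each term on the right containing $\hat w$ or $\hat\phi$ gains a factor $\rho^{-1}\leq C/t$ in the norm required by Lemma \ref{model}. That lemma gives
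\[
Y\leq C\|h\|_{**}+\frac CtY+C_t\|\eta\|_{C^{2,1/2}(r\leq2t)} .
\]
Fix $t$, depending only on $m$, with $C/t\leq1/2$. Interior Schauder estimates in the discs $r_j\leq3t$ then yield
\begin{equation}\label{outer}
\|\eta\|_*\leq C\Big(\|h\|_{**}+\max_j\big(|\lambda_j|+\|\eta\|_{L^\infty(r_j\leq3t)}\big)\Big).
\end{equation}

\emph{Step 2: the a priori estimate.} If the estimate fails, there is a sequence $\ve\to0$, with admissible lists, parameters and solutions, along which $\|\eta\|_*+\max_j|\lambda_j|=1$ and $\|h\|_{**}\to0$. By \eqref{outer}, for each term of the sequence there is an index $j$ with
\[
|\lambda_j|+\|\eta\|_{L^\infty(r_j\leq3t)}\geq c .
\]
Along a subsequence, $d_j$ is constant, $\lambda_j$ converges, and by Schauder estimates $(\bar\gamma_j\eta)(a_j+\cdot)$ converges in $C^2_{loc}(\R^2)$. Since $\ell\to\infty$ and $R\to\infty$, it follows from \eqref{core} that the limit satisfies the equation and the orthogonality condition of Lemma \ref{liouville}. It satisfies the growth condition because $\|\eta\|_*\leq1$ and $\mu\leq1$. So both limits vanish, a contradiction.

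\emph{Step 3: existence.} In this step the parameters are fixed, and constants may depend on them. Since $u=1$ and $B=0$ for $|X|\geq6R$, we have
\[
\cL=\cL_\infty+\mathcal K,\qquad\cL_\infty\eta=\Delta\eta-2\re\eta,
\]
where $\mathcal K$ is of first order, with smooth coefficients supported in $|X|\leq6R$. Let $\mathcal Y$ be the Banach space of symmetric $C^{0,1/2}$ functions supported in that ball.

For $f\in\mathcal Y$, or for $f=h$, define $\cL_\infty^{-1}f$ by solving separately for the real part and for the odd imaginary part, as in Lemma \ref{model}. The result is symmetric, lies in $C^{2,1/2}_{loc}$, and has finite norm $\|\cdot\|_*$. Here we use that a compactly supported piece of $\re f$ contributes a function which decays exponentially together with its derivatives.

With $\eta=\cL_\infty^{-1}(h+f)$, problem \eqref{projected} becomes an equation in $\mathcal Y\times\R^N$ for the operator
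\[
(f,\lambda)\mapsto\Big(f+\mathcal K\cL_\infty^{-1}f-\sum_j\lambda_jZ_j,\ \Big(\int\langle\cL_\infty^{-1}f,Z_j\rangle\Big)_j\Big).
\]
This is a compact perturbation of the identity. It is injective by Step 2, hence invertible.
\end{proof}

\subsection{The nonlinear problem}

For a symmetric $\eta\in C^{2,1/2}_{loc}$ with $\|\eta\|_*$ small, set
\[
U_\eta=(1-\chi_1)(u+\eta)+\chi_1(A+w)e^{i(\Theta+\phi)} .
\]
In $r\geq2$ write $f=A+w$ and $\Psi=\Theta+\phi$, and let $\mathbf e=\nabla y$. There
\[
E(U_\eta)=e^{i\Psi}\Big(P+i\frac AfQ\Big),
\]
where
\[
P=\Delta f+\big(1-f^2-|\nabla\Psi|^2-\ve\partial_y\Psi\big)f,\qquad Q=\frac1A\Div\Big(f^2\Big(\nabla\Psi+\frac\ve2\mathbf e\Big)\Big).
\]
Our norm does not make $\phi$ uniformly small. We therefore remove the factor $e^{i\phi}$, by defining
\[
\cF(\eta)=(1-\chi_2)E(U_\eta)+\chi_2e^{i\Theta}(P+iQ).
\]
At each point, $\cF(\eta)=\mathcal M_\eta E(U_\eta)$ for a real-linear map $\mathcal M_\eta$ of $\mathbb C$. This map is the identity for $r\leq2$, differs from it by $O(\|\eta\|_*)$ for $r\leq4$, and is invertible for $r\geq4$ because $f>0$. The $Z_j$ are supported in $r\leq1$. Hence, for small $\|\eta\|_*$,
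\begin{equation}\label{equiv}
\cF(\eta)=\sum_j\lambda_jZ_j\quad\Longleftrightarrow\quad E(U_\eta)=\sum_j\lambda_jZ_j .
\end{equation}
Let $\cN(\eta)=\cF(\eta)-E(u)-\cL\eta$. It is symmetric, and $\cN(0)=0$.

\begin{lemma}\label{lip}
If $\|\eta\|_*,\|\tilde\eta\|_*\leq c$, then
\[
\|\cN(\eta)-\cN(\tilde\eta)\|_{**}\leq C\big(\ve+\|\eta\|_*+\|\tilde\eta\|_*\big)\|\eta-\tilde\eta\|_* .
\]
\end{lemma}

\begin{proof}
On each disc $r_j\leq9$, $\cF$ is a smooth map from a fixed ball of $C^{2,1/2}$ to $C^{0,1/2}$, with uniformly bounded second derivative. Since $U_\eta=u+\eta$ to first order, its derivative at $0$ is
\[
\eta\mapsto E'(u)\eta+(\mathcal M_0'\eta)E(u).
\]
By Lemma \ref{coeff} and \eqref{core}, both $E'(u)$ and $\cL$ differ from $\gamma_jL_{d_j}\bar\gamma_j$ by first order operators with coefficients $O(\ve)$. Together with Lemma \ref{error}, this gives the estimate in $r\leq9$.

For $r\geq4$, put $\tilde D=D+\frac\ve2\mathbf e$. Expanding $P$ and $Q$ gives $\cN=e^{i\Theta}(\cN_1+i\cN_2)$, with
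\begin{align*}
\cN_1={}&-\big(D\cdot(B+\nabla\Theta)+\ve\partial_y\Theta\big)w-2A\tilde D\cdot\nabla\phi\\
&-2w(B+\tilde D)\cdot\nabla\phi-(A+w)|\nabla\phi|^2-3Aw^2-w^3,\\
A\cN_2={}&2w\Div(AB)+\Div\big[2Aw\tilde D+w^2(B+\tilde D)+(2Aw+w^2)\nabla\phi\big].
\end{align*}
Both $\cN_1$ and the expression in square brackets are polynomials in $(w,\nabla\phi)$ without constant term. By Lemma \ref{coeff}, the $k$-th derivatives of their coefficients are $O(\rho^{-k})$, and $O(\ve\rho^{-k})$ for the linear terms. Since $\omega\leq1$, \eqref{product} gives the required Lipschitz bound for these polynomials in $\|\cdot\|_{1,\omega}$, and hence for the divergence in $\|\cdot\|_{0,\omega/\rho}$. For the remaining term we use the bound on $\Div(AB)$ and $R^{-1}\leq C\ve$.
\end{proof}

\begin{proposition}\label{nonlinear}
For small $\ve$, every admissible $\mathbf d$ and all parameters $(g,\nu)$, there are a symmetric $\eta$ with $\|\eta\|_*\leq C\kappa$ and $\lambda\in\R^N$ such that $U=U_\eta$ satisfies
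\begin{equation}\label{almost}
E(U)=\sum_j\lambda_jZ_j .
\end{equation}
For fixed $\mathbf d$, the pair $(U,\lambda)\in C^2_{loc}\times\R^N$ depends continuously on $(\ve,g,\nu)$.
\end{proposition}

\begin{proof}
Let $\mathcal G:h\mapsto\eta$ be the solution operator of Proposition \ref{linear}. By Lemmas \ref{error} and \ref{lip}, the map $h\mapsto-E(u)-\cN(\mathcal Gh)$ is a contraction of a ball $\|h\|_{**}\leq C\kappa$. If $h$ is its fixed point, then $\eta=\mathcal Gh$ satisfies $\cF(\eta)=\sum_j\lambda_jZ_j$. By \eqref{equiv} this is \eqref{almost}.

Applying Proposition \ref{linear} and Lemma \ref{lip} to a difference shows that there is only one solution of size $O(\kappa)$ satisfying the orthogonality conditions. Now take a convergent sequence of parameters. The weights and the coefficients converge locally uniformly, the $\lambda$ are bounded, and the $\eta$ are bounded in $C^{2,1/2}_{loc}$ by Schauder estimates. Every subsequential limit in $C^2_{loc}\times\R^N$ is a solution of size $O(\kappa)$ of the limiting problem. Continuity follows from uniqueness.
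\end{proof}

\subsection{Projection on the translation modes}

Let $U$ be given by Proposition \ref{nonlinear}. For $r\geq2$ we have $U=(A+w)e^{i(\Theta+\phi)}$, with
\begin{equation}\label{pointwise}
|w|+\rho|\nabla w|+\rho^{-1}|\phi|+|\nabla\phi|\leq C\kappa\omega .
\end{equation}
For fixed parameters, $\omega=O(|z|^{-5/4})$ at infinity. In particular $\phi\to0$ and $U\to1$. In this subsection $\iint$ denotes integration with respect to $dx\,dy$, over $x>0$ when $m\geq3$.

\begin{lemma}\label{energy}
For each $j$,
\begin{gather*}
\iint_{r_j\leq\ell}|\partial_xU|^2=\pi d_j^2|\ln\ve|+O(1),\qquad\iint_{r_j\leq\ell}|\partial_yU|^2=\pi d_j^2|\ln\ve|+O(1),\\
c\leq\iint_{r_j\leq\ell}(1-|U|^2)^2\leq C .
\end{gather*}
Moreover, with $V=(1+|x|/R)^{m-2}$,
\[
\iint_{r\geq\ell}|\nabla U|^2V\leq CN\ln|\ln\ve|,\qquad\iint_{r\geq\ell}(1-|U|^2)^2V\leq CN .
\]
\end{lemma}

\begin{proof}
For $2\leq r_j\leq\ell$, Lemma \ref{coeff} and \eqref{pointwise} give
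\[
|\partial_xU|^2=d_j^2(\partial_x\theta_j)^2+O\big(r^{-4}+\ve r^{-1}+\kappa r^{-7/4}+\kappa^2r^{-3/2}\big).
\]
The same holds for $\partial_y$, and $(1-|U|^2)^2\leq C(r^{-4}+\kappa^2r^{-3/2})$. The error terms have bounded integrals, because $\kappa\ell^{1/4}\leq C$. In $r_j\leq2$, $U$ is close to $\pm v_{d_j}$ in $C^1$. This proves the first three assertions.

For $r\geq\ell$ we have
\[
|\nabla U|^2\leq C\big(\rho^{-2}\mathbf 1_{|z|\leq6R}+\kappa^2\omega^2\big),\qquad(1-|U|^2)^2\leq C\big(\ell^{-4}\mathbf 1_{r\leq2\ell}+\kappa^2\omega^2\big).
\]
In this region $\rho\geq c(\ell+t(x)+|y|)$, where $t(x)=\min_j|x-a_j|$. Each gap has length at most $C\ell$. Integrating first in $y$, we obtain
\begin{align*}
\iint_{r\geq\ell,\,|z|\leq6R}\rho^{-2}&\leq C\int_{-6R}^{6R}\frac{dx}{\ell+t(x)}\leq C\Big(N+\ln\frac R\ell\Big)\leq CN\ln|\ln\ve|,\\
\iint_{r\geq\ell,\,|z|\leq6R}\omega^2&\leq C\int_{-6R}^{6R}\frac{dx}{(\ell+t(x))^{1/2}}\leq C\big(N\ell^{1/2}+R^{1/2}\big).
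\end{align*}
For $|z|\geq6R$ we have $\omega^2V\leq C|z|^{-3/2}(R/|z|)^{m-1}$, whose integral is at most $CR^{1/2}$. Finally $\kappa^2\ell^{1/2}\leq C$, and $\kappa^2R^{1/2}\leq2+2\ve^2R^{1/2}\leq CN$.
\end{proof}

Let
\[
I_j=\iint\langle Z_j,\partial_xU\rangle=\iint\beta|\partial_xv_{d_j}|^2+O(\kappa)>0,
\]
and define
\[
G_k=\frac1{\pi\ve}\sum_{j>k}\lambda_jI_j,\qquad0\leq k\leq N-1 .
\]
These are continuous functions of the parameters. If they all vanish, then $\lambda=0$.

\begin{proposition}\label{flux}
Uniformly in $\mathbf d$, $k$ and $(g,\nu)$,
\[
G_k=T_k-s_k+\nu\frac{K_k}K+O\big(|\ln\ve|^{-1/4}\big),\qquad1\leq k\leq N-1 .
\]
If $m=2$, then $G_0=0$. If $m\geq3$, then $G_0=\nu-1+O(|\ln\ve|^{-1/4})$.
\end{proposition}

\begin{proof}
We have the identity
\begin{equation}\label{stress}
\langle E(U),\partial_xU\rangle=\partial_xJ_1+\partial_yJ_2+\frac{m-2}x|\partial_xU|^2,
\end{equation}
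where
\begin{align*}
J_1&=\frac12|\partial_xU|^2-\frac12|\partial_yU|^2-\frac14(1-|U|^2)^2-\frac\ve2\langle iU,\partial_yU\rangle,\\
J_2&=\langle\partial_xU,\partial_yU\rangle+\frac\ve2\langle iU,\partial_xU\rangle .
\end{align*}
By \eqref{pointwise}, $J_1$ and $J_2$ are $O(|z|^{-5/4})$, so there is no flux at infinity. For $m=2$, integration over the plane gives $G_0=0$.

Let $x_k=(a_k+a_{k+1})/2$ for $k\geq1$, and $x_0=R/2$. Integrating \eqref{stress} over $x>x_k$ and using \eqref{almost}, we get
\begin{equation}\label{cut}
\pi\ve G_k=-\int_\R J_1(x_k,y)\,dy+(m-2)\iint_{x>x_k}\frac{|\partial_xU|^2}x .
\end{equation}
On the line $x=x_k$ we have $A=1$ and $\rho\geq c(\ve^{-1}+|y|)$. By \eqref{pointwise},
\[
J_1=\frac12\big((\partial_x\Theta)^2-(\partial_y\Theta)^2\big)-\frac\ve2(\partial_y\Theta+\partial_y\phi)+O\big(\kappa\rho^{-7/4}+\kappa^2\rho^{-3/2}\big).
\]
By \eqref{kappa}, the integral of the error term is
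\[
O\big(\kappa\ve^{3/4}+\kappa^2\ve^{1/2}\big)=O\big(\ve|\ln\ve|^{-1/4}\big).
\]
Since $\phi$ vanishes at infinity, $\int\partial_y\phi\,dy=0$. By \eqref{theta0}, $\int\partial_y\Theta\,dy=-2\pi s_k$. For $|y|\leq R$ the first term of $J_1$ equals $-\frac12\re H^2$, and for $|y|\geq R$ both expressions are $O(y^{-2})$. For $k\geq1$, Lemma \ref{field} therefore shows that its integral is $-\pi\ve T_k+O(R^{-1})$. For $k=0$ its integral is $O(R^{-1})$, because $\rho\geq c(R+|y|)$ on that line. With the convention $T_0=0$, we conclude that
\[
-\int_\R J_1(x_k,y)\,dy=\pi\ve(T_k-s_k)+O\big(\ve|\ln\ve|^{-1/4}\big).
\]

It remains to treat the last term of \eqref{cut} for $m\geq3$. On the discs $r_j\leq\ell$ we have $x=R\,(1+O(|\ln\ve|^{-1}))$, and $x\geq R/2$ in the whole domain of integration. By Lemma \ref{energy} and \eqref{radius}, this term equals
\[
\frac{m-2}R\Big(\pi K_k|\ln\ve|+O(N\ln|\ln\ve|)\Big)=\pi\ve\nu\frac{K_k}K+O\Big(\ve\,\frac{\ln|\ln\ve|}{|\ln\ve|}\Big).
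\]
Since $s_0=1$ and $K_0=K$, all the assertions follow.
\end{proof}

\subsection{Proof of the main results}

We use the Poincar\'e-Miranda theorem \cite{Ku}: a continuous map from a closed box in a Euclidean space into that space has a zero, provided that for each $k$ its $k$-th component is nonnegative on one of the two faces orthogonal to the $k$-th axis and nonpositive on the other.

\begin{proof}[Proof of Theorem \ref{strings}]
Choose $\ve_0=\ve_0(m)$ so that Proposition \ref{nonlinear} applies and the errors in Proposition \ref{flux} are smaller than $1/20$ in absolute value. By Proposition \ref{faces}, for $1\leq k\leq N-1$,
\[
G_k>0\ \text{ if }g_k=\delta_k,\qquad G_k<0\ \text{ if }g_k=400 .
\]
If $m=2$, then $G_0\equiv0$. If $m\geq3$, then $G_0<0$ for $\nu=7/8$ and $G_0>0$ for $\nu=9/8$. Hence there are parameters for which all the $G_k$ vanish. For these, $\lambda=0$ and $U$ solves \eqref{TW}. When $m\geq3$ we also get $\nu=1+o(1)$, which gives the stated value of $a_j$.

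Assertion (i) follows from Lemma \ref{coeff} and $\|\eta\|_*\leq C\kappa$. The formulas for the energy follow from Lemma \ref{energy}, since $dX=|\mathbb S^{m-2}|x^{m-2}dx\,dy$ for $m\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{strings}(i) and $S_d'>0$, after decreasing $\ve_0$ the set $\{|U|<1/2\}$ has exactly $N$ components. In the $z$ plane the $j$-th one is close to a disc of fixed radius centered at $a_j$, and $U$ has degree $d_j$ around it. For $m=2$, an isometry matching two such sets preserves or reverses the order of the components. For $m\geq3$ it preserves their order, which is that of their diameters. Thus solutions which are not distinct have the same list $(|d_1|,\dots,|d_N|)$ up to reversal.

For $M=3$ and given $n$ there are at least $2^{n/2}$ admissible lists. They give at least $2^{n/2-1}$ distinct solutions, each with
\[
\cE(U)\leq C\ve^{2-m}\big((n+1)|\ln\ve|\big)^{m-1}.
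\]
Take the largest $n$ for which the right-hand side is at most $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{momentum}]
For a finite energy solution of \eqref{TW} in $\R^2$ tending to $1$, the Pohozaev identities (see \cite{BGS1}) give
\[
\mathcal P(U)=\Pi:=\frac1{2\ve}\int_{\R^2}(1-|U|^2)^2 .
\]
For the function $U$ of Proposition \ref{nonlinear}, $\Pi$ is continuous in $(\ve,g)$, by \eqref{pointwise} and dominated convergence. Lemma \ref{energy} gives $C_1>1$ such that
\[
\frac N{C_1\ve}\leq\Pi\leq\frac{C_1N}\ve .
\]
Let $\mathbf d$ be admissible with $C_1N<\ve_0p$. We treat $\ve\in[N/(C_1p),\,C_1N/p]$ as an additional unknown. We have $\Pi\geq p$ at the left endpoint and $\Pi\leq p$ at the right one. The Poincar\'e-Miranda theorem, applied to $(G_1,\dots,G_{N-1},\Pi-p)$, gives a traveling wave with degrees $\mathbf d$ and momentum $p$. We take the largest $N$ allowed and count the lists as in the preceding proof.
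\end{proof}

\end{document}
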